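# Global well-posedness for defocusing dispersive equations on the line with bounded data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhao proved local well-posedness of semilinear dispersive equations in uniformly local Sobolev spaces that impose no decay at infinity. On the line his range is $s>1/2$. We prove that, for defocusing equations on the line, these solutions are global throughout that range. The nonlinearity may have any degree and the dispersion any order greater than one. If the dispersion relation is curved, the norm grows at most polynomially. In particular, for every integer $k\ge1$, the equation $iu_t+u_{xx}=|u|^{2k}u$ has a global solution for every datum in $C_b^{r}(\mathbb R)$, $r>1$. To our knowledge this was previously known only in the integrable case $k=1$.

## 1. Introduction

We consider
$$
i\partial_tu=a(D)u+f(u),\qquad u(0)=u_0,\qquad x\in\mathbb R,\quad D=-i\partial_x. \tag{1.1}
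$$
Fix $\sigma>0$ and put $m=\sigma+1$. We assume throughout:

**(A)** The symbol $a\in C^1(\mathbb R)\cap C^\infty(\mathbb R\setminus\{0\})$ is real. It satisfies $|a^{(j)}(\xi)|\lesssim_j|\xi|^{m-j}$ for $|\xi|\ge1$ and $j\ge0$, and $\xi a'(\xi)\gtrsim|\xi|^m$ for large $|\xi|$. For some $\nu\in(0,1)$, it satisfies $|a^{(j)}(\xi)|\lesssim|\xi|^{1+\nu-j}$ for $0<|\xi|\le1$ and $j=2,3$. (The last condition is automatic for smooth $a$.)

**(G)** $f=\partial G/\partial\bar z$, where $G$ is a real-valued polynomial in $z,\bar z$ of degree $p+1\ge4$, and $G(z)\gtrsim|z|^{p+1}$ for large $|z|$.

For the growth bound we also assume:

**(C)** $|a''(\xi)|\gtrsim|\xi|^{m-2}$ for large $|\xi|$.

Conditions (A) and (C) hold for $a=|\xi|^m$, and for real polynomials of even degree $m$ with positive leading coefficient. Condition (G) holds for $f(u)=P(|u|^2)u$ whenever $P$ is a nonconstant real polynomial with positive leading coefficient. It does not require gauge invariance.

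Let $g_N$, $N=1,2,4,\dots$, be the Littlewood–Paley pieces of $g$, and set
$$
\|g\|_{(N)}=\sup_{|J|=N^\sigma}\|g\|_{L^2(J)},\qquad \|g\|_{X^s}^2=\sum_NN^{2s}\|g_N\|_{(N)}^2,
$$
where $J$ ranges over intervals. Then $X^s$ is Zhao's space $\ell^\infty_{\mathsf A(\xi)}H^s(\mathbb R)$ for $\mathsf A=ia$. Solutions are understood in the Duhamel sense.

### Known results

Zhao's main theorem [17], in dimension one and without the derivative nonlinearity, gives local well-posedness in $X^s$ for $s>1/2$. He also proves that spatial almost periodicity persists locally in time. Global existence is left open.

Dodson, Soffer and Spencer [5] obtained global solutions for bounded data on the lattice, and on the line for a regularised nonlinearity. The best results for general bounded data concern the cubic nonlinear Schrödinger equation (NLS):

- Kotani, Wang, Xu and Zhang [11] prove global well-posedness for both signs in the modulation space $M^5_{\infty,1}$. They also construct global classical solutions for $W^{5,\infty}$ data.
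- Klaus [9] proves global well-posedness for the defocusing sign in $M^{\infty,1}$.

Both proofs depend on complete integrability. For non-integrable NLS, the global Cauchy theories for non-decaying data known to us need special structure at infinity. They cover finite-energy perturbations of a constant-modulus background [6], a class of limit periodic data [13], and $H^1(\mathbb R)+H^{5/2+}(\mathbb T)$ [10].

### New results

**Theorem 1.** Assume (A) and (G), and let $s>1/2$. For every $u_0\in X^s$, equation (1.1) has a unique solution $u\in C(\mathbb R;X^s)$. For every $T$, the map $u_0\mapsto u\in C([-T,T];X^s)$ is Lipschitz on bounded subsets of $X^s$.

**Theorem 2.** Assume also (C). There is an exponent $A=A(m,p,s)$ such that, whenever $\|u_0\|_{X^s}\le R$,
$$
\|u(t)\|_{L^\infty}+\|u(t)\|_{X^s}\le C_R\langle t\rangle^{A}\qquad(t\in\mathbb R).
$$

**Corollary 3.** These theorems apply, for some $s>1/2$, to every $u_0$ in the Hölder space $C_b^r(\mathbb R)$ or in $H^r_{\rm uloc}(\mathbb R)$ with $r>m/2$. If $u_0\in X^s$ is Bohr almost periodic with frequencies in an additive subgroup of $\mathbb R$, then so is $u(t)$ for every $t\in\mathbb R$.

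Thus, for defocusing equations on the line, Zhao's two theorems hold for all time, with no additional regularity, smallness or arithmetic assumption. For example, the defocusing quintic NLS with datum $\cos x+\cos\sqrt2x$ has a global solution.

For the cubic NLS, Theorem 1 does not contain the results of [9, 11], but it covers new data. If $\phi\ne0$ is Schwartz with Fourier support in $[-\frac14,\frac14]$, then $\sum_{n\ge1}n^{-1}e^{inx}\phi(x-2^n)$ lies in $X^s$ for $s<1$ and not in $M^{\infty,1}$.

No global theorem holds in the full generality of [17]. The focusing quintic NLS has blow-up solutions [7], and so do certain defocusing equations in high dimensions [12]. We make no claim about $d\ge2$ or about derivative nonlinearities.

### Method

In unit time, a wave of frequency $N$ crosses a region of length $N^\sigma$, which contains energy of order $N^\sigma$. This energy may concentrate, so an estimate through $\|u\|_{L^\infty}$ does not close. However, the wave outruns the *nonlinear* energy density of $u_{\le\epsilon N}$, and therefore feels only its spatial average.

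Proposition 9 expresses this as a bound for $\iint\langle u\rangle^{p+1}|u_N|^2$. Its error terms contain only the power $\langle u\rangle^{p-1}$. The resulting recursion over frequencies is sublinear, and it closes with no loss in $N$ (Proposition 10).

We use several known ideas:

- truncated energies, from the I-method [3];
- one-dimensional interaction functionals [2, 14], in a density–flux form close to [8];
- induction on frequency, as in long-time Strichartz estimates [4];
- spatial windows that grow with the time horizon [5, 9].

Section 6 also uses short-time Strichartz estimates [1], a normal form [15] and frequency envelopes [16].

## 2. Preliminaries

Implicit constants depend only on $a,G,s$ unless indicated otherwise. Replacing $a$ by $a+C$ and $G$ by $G-C|z|^2+C'$ does not change (1.1). We therefore assume
$$
a(\xi)\sim\langle\xi\rangle^m,\qquad G(z)\sim\langle z\rangle^{p+1},
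$$
and put $b=\sqrt a$. We write $f'(z)h=f_z(z)h+f_{\bar z}(z)\bar h$.

The letters $K,M,N,Q$ denote dyadic integers. Fix a real even $\varphi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Put $P_{\le N}=\varphi(D/N)$, $P_{>N}=1-P_{\le N}$, $P_1=P_{\le1}$, and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. Write $g_N=P_Ng$, and similarly $g_{\le N}$ and $g_{>N}$. For $N\ge2$, let $\widetilde P_N$ be a smooth cutoff to $N/4\le|\xi|\le4N$ with $\widetilde P_NP_N=P_N$. The *spectrum* of a function is the support of its spatial Fourier transform.

The norms $\|\cdot\|_{(N)}$ are translation invariant, so convolution with an $L^1$ kernel is bounded in each of them. Also
$$
\|g\|_{(M)}\le\|g\|_{(N)}\lesssim(N/M)^{\sigma/2}\|g\|_{(M)}\qquad(M\le N). \tag{2.1}
$$
Let $\eta_N(x)=N\langle Nx\rangle^{-1-\nu/2}$. If $F\ge0$, $n\ge1$, and $g$ has spectrum in $[-2N,2N]$, then
$$
\|\eta_N*F\|_\infty\lesssim N\sup_{|J|=1}\int_JF,\qquad |g|^n\lesssim_n\eta_N*|g|^n. \tag{2.2}
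$$
The second bound is Jensen's inequality applied to $g=P_{\le4N}g$. In particular,
$$
\|g_N\|_\infty\lesssim N^{1/2}\|g_N\|_{(N)}, \tag{2.3}
$$
so $X^s\subset C_b(\mathbb R)$.

### Local theory

The next lemma is due to Zhao [17]. We include a short proof because (A) allows symbols such as $|\xi|^m$.

**Lemma 4.** Equation (1.1) is locally well-posed in $X^s$. Solutions continue as long as $\|u(t)\|_\infty$ stays bounded. Uniform $L^\infty$ bounds on $[0,T]$ for a bounded set of data imply uniform $X^s$ bounds and Lipschitz dependence on $[0,T]$.

*Proof.* Let $N\ge2$ and $|t|\le1$. Integration by parts shows that the kernel $k_{t,N}$ of $e^{-ita(D)}\widetilde P_N$ satisfies
$$
|k_{t,N}(x)|\lesssim N\langle Nx\rangle^{-2}\qquad(|x|\ge CN^\sigma). \tag{2.4}
$$
Given $|J|=N^\sigma$, split $g_N$ into its part within distance $CN^\sigma$ of $J$ and the rest. Using Plancherel for the first part and (2.4) for the second gives $\|e^{-ita(D)}g_N\|_{(N)}\lesssim\|g_N\|_{(N)}$. The same holds for $N=1$, since $C_c^1$ symbols have integrable kernels. Functions with compact spectrum are dense in $X^s$, so $e^{-ita(D)}$ is a strongly continuous group.

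For $N\ge16$ we have $P_N(gh)=P_N(g_{>N/16}\,h+g_{\le N/16}\,h_{>N/16})$. With (2.1), this gives
$$
\|gh\|_{X^s}\lesssim\|g\|_{X^s}\|h\|_\infty+\|g\|_\infty\|h\|_{X^s}.
$$
The contraction principle and Gronwall's inequality give the assertions. ∎

Frequency truncations of a solution are $C^1$ in $t$ with values in $C_b^\infty$. This justifies the differential identities below.

### Averaged bounds

For nonnegative functions $F_i(t,x)$ and $\lambda>0$, write $|g|\prec\lambda F_1\cdots F_n$ if
$$
|g(t,x)|\le\int\prod_{i=1}^nF_i(t,x-y_i)\,d\mathfrak m(y)
$$
for a positive measure $\mathfrak m$ of mass $O(\lambda)$ that is independent of $(t,x)$. An integer power counts as that many factors. Such bounds can be multiplied, composed, and convolved with integrable kernels.

Let $u$ be a solution on a compact interval $I$ with $|I|\le1$, and put $U=\langle u\rangle$. Then $\langle u_{\le N}\rangle\prec U$ and $|u_{>N}|\prec U$. Define the translation-invariant seminorms
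$$
[h]_{n,N}^2=\sup_{y\in\mathbb R,\ |J|=N^\sigma}\int_I\int_JU(t,x+y)^n\,|h(t,x)|^2\,dx\,dt.
$$
By the arithmetic–geometric mean inequality,
$$
|g|\prec\lambda U^{p-1}|h|^2\quad\Longrightarrow\quad\|g\|_{L^1(I\times J)}\lesssim\lambda[h]_{p-1,N}^2\quad\text{for }|J|\lesssim N^\sigma. \tag{2.5}
$$

### Fluxes

**Lemma 5.** Let $q$ be a real symbol whose kernel satisfies $|k(y)|\le\lambda Q^2\langle Qy\rangle^{-2-\nu}$. For $g,h\in C_b^\infty$, put
$$
\Phi_q(g,h)(x)=\int k(y)\,y\int_0^1g(x-\tau y)\,\overline{h(x+(1-\tau)y)}\,d\tau\,dy.
$$
Then
$$
\partial_x\Phi_q(g,h)=g\,\overline{q(D)h}-(q(D)g)\,\bar h, \tag{2.6}
$$
and $|\Phi_q(g,h)|\le\lambda(\eta_Q*|g|)(\eta_Q*|h|)$.

*Proof.* On the inner integrand, $y\partial_x=-\partial_\tau$. Together with $k(y)=\overline{k(-y)}$, this gives (2.6). For the bound, substitute $x_1=x-\tau y$ and $x_2=x+(1-\tau)y$. Then $dx_1dx_2=|y|\,d\tau\,dy$ and $|x-x_i|\le|y|$, so $|k(y)|\le\lambda\eta_Q(x-x_1)\eta_Q(x-x_2)$. ∎

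The lemma applies to $a(D)P_Q$ with $\lambda\sim Q^\sigma$, and to $b(D)P_Q$ with $\lambda\sim Q^{m/2-1}$. For $Q\ge2$ this follows from the symbol bounds. For $Q=1$, the symbol $q$ is in $C_c^1$, with $|q''|\lesssim|\xi|^{\nu-1}$ and $|q'''|\lesssim|\xi|^{\nu-2}$. Split $\int e^{iy\xi}q''\,d\xi$ at $|\xi|=1/|y|$ and integrate by parts in the outer region. The result is $O(|y|^{-\nu})$, as required.

For $g,h$ with spectrum in $|\xi|\lesssim N$, define $\Phi_a$ and $\Phi_b$ by summing these dyadic fluxes over $Q\le CN$, with $C$ large. Then (2.6) holds for $q=a,b$, and
$$
\begin{aligned}
|\Phi_a(g,h)|&\lesssim\sum_{Q\lesssim N}Q^\sigma(\eta_Q*|g|)(\eta_Q*|h|)\prec N^\sigma|g||h|,\\
|\Phi_b(g,h)|&\lesssim\sum_{Q\lesssim N}Q^{m/2-1}(\eta_Q*|g|)(\eta_Q*|h|).
\end{aligned}\tag{2.7}
$$

Fix $\chi_0\in C_c^\infty$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[0,1]$.

**Lemma 6.** Let $T\ge1$ and $0\le t\le T$. Suppose $\partial_t\rho+\partial_xj=S$ on $[0,t]$, where $\rho\ge0$ is bounded and $|j|\prec N^\sigma\rho$. Then
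$$
\sup_{|J|=N^\sigma}\int_J\rho(t)\lesssim T\sup_{|J|=N^\sigma}\int_J\rho(0)+\sup_{\chi,\ t'\le t}\Big|\int_0^{t'}\!\!\int\chi S\Big|,
$$
where $\chi$ ranges over the translates of $\chi_0(x/(TN^\sigma))$.

*Proof.* We have $|\int\chi'j\,dx|\lesssim T^{-1}\sup_\chi\int\chi\rho\,dx$. Apply Gronwall's inequality to $\sup_\chi\int\chi\rho\,dx$. ∎

## 3. Local conservation laws

Put
$$
\alpha=2s-1>0,\qquad\kappa=\frac{p-1}{p+1},\qquad\theta=\frac p{p+1},\qquad B=(p+2)m.
$$
Fix a negative power of two $c\le1/(16p)$. Define
$$
e_N=|b(D)u_{\le N}|^2+G(u_{\le N}),\qquad
\mathcal E_N(t)=N^{-\sigma}\sup_{|J|=N^\sigma}\int_Je_N,\qquad
\mu_N(t)=N\|u_N(t)\|_{(N)}^2.
$$
On the interval $I$, put $\bar\mu_N=\sup_I\mu_N$ and
$$
Y_N=N[u_N]_{p+1,N}^2,\qquad Z_N=N[u_N]_{p-1,N}^2,\qquad\zeta_N=N[u_{>cN}]_{p-1,N}^2,
$$
the last for $cN\ge1$. Hölder's inequality and the bound $\sum_{M>cN}(N/M)^{1/2}\lesssim1$ give
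$$
Z_N\le Y_N^\kappa\big(|I|\bar\mu_N\big)^{1-\kappa},\qquad
\zeta_N\lesssim\sup_{M>cN}Z_M,\qquad
N\|u_{>cN}\|_{(N)}^2\lesssim\sup_{M>cN}\mu_M. \tag{3.1}
$$

A *weight with base $K$* is a positive sequence $\omega$ such that
$$
\omega_N=(K/N)^B\quad(N\le K),\qquad 2^{-2\alpha}\le\omega_{2N}/\omega_N\le2^{-\alpha/2}\quad(N\ge K).
$$
Every weight is decreasing and satisfies $\omega_N\lesssim\omega_{2N}$ and $\sum_{N\ge K}\omega_N^{1/2}\lesssim1$.

We call $u$ **$(K,E,\omega)$-controlled** on a time interval if $K\ge K_*$, $1\le E\le K^{\sigma/p}$, $\omega$ is a weight with base $K$, and throughout the interval
$$
\mathcal E_N(t)\le E,\qquad\mu_N(t)\le\omega_N\qquad\text{for all }N\ge K.
$$
Here $K_*=K_*(a,G,s)$ is a large constant, which we may enlarge finitely many times. Implicit constants are independent of $K,E,\omega$ and $I$.

In the rest of this section and in Section 4, $u$ is $(K,E,\omega)$-controlled on $I$, and $|I|\le1$. Set $\Lambda_N=E\max(1,K/N)^\sigma$.

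**Lemma 7.** On $I$,
$$
\mathcal E_N+\mu_N+\|u_{>N}\|_\infty^2\lesssim\Lambda_N,\qquad\mu_N\lesssim E\omega_N\qquad(N\ge2), \tag{3.2}
$$
$$
\|U\|_\infty^{p-1}\lesssim K^{m\theta},\qquad(N^\sigma\Lambda_N)^\kappa\le N^\sigma\quad(N\ge K^\theta). \tag{3.3}
$$

*Proof.* For $2\le N\le K/2$ we have $u_{\le N}=P_{\le N}u_{\le K}$ and $u_N=b(D)^{-1}P_Nb(D)u_{\le K}$. Jensen's inequality gives
$$
e_N+N^m|u_N|^2\lesssim\eta_N*e_K.
$$
Hence $\mathcal E_N+\mu_N\lesssim N^{-\sigma}K^\sigma E=\Lambda_N\le E\omega_N$. For $N\ge K$ the bounds on $\mathcal E_N$ and $\mu_N$ are hypotheses. By (2.3), $\|u_{>N}\|_\infty\lesssim\sum_{M>N}\mu_M^{1/2}$. This completes (3.2) and also gives $\|u_{>K}\|_\infty\lesssim1$.

By (2.2), $\|u_{\le K}\|_\infty^{p+1}\lesssim K^mE$. Since $E^\kappa\le K^{\sigma(\theta-\kappa)}$, we get $\|U\|_\infty^{p-1}\lesssim(K^mE)^\kappa\le K^{m\theta}$. Likewise $(N^\sigma\Lambda_N)^\kappa\le\max(N,K)^{\sigma\theta}\le N^\sigma$ for $N\ge K^\theta$. ∎

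### Mass

Given $N\ge K^\theta$, write
$$
\ell=u_{\le cN},\qquad h=u_{>cN}.
$$
Every polynomial of degree at most $p$ in $\ell,\bar\ell$ has spectrum in $|\xi|\le N/8$. Thus $u_N=P_Nh$ and $P_Nf(u)=P_N(f(u)-f(\ell))$, so
$$
|u_N|\prec|h|,\qquad|P_Nf(u)|\prec U^{p-1}|h|. \tag{3.4}
$$
By (2.6),
$$
\partial_t|u_N|^2+\partial_x\operatorname{Im}\Phi_a(u_N,u_N)=\Sigma_N:=2\operatorname{Im}\big(\bar u_NP_Nf(u)\big). \tag{3.5}
$$
Lemma 6 with $T=1$, together with (2.5), (2.7) and (3.4), gives a constant $C_1\ge1$ such that
$$
\bar\mu_N\le C_1\big(\mu_N(\min I)+\zeta_N\big). \tag{3.6}
$$

### Energy

Fix a nonnegative Schwartz function $\varpi$ with integral $1$ and spectrum in $[-\frac12,\frac12]$. Let $\Pi_N$ be convolution with $N\varpi(Nx)$, and put $\tilde e_N=\Pi_Ne_N$. By (2.2), $e_N\lesssim\eta_N*e_N$. Also $\eta_N\lesssim\Pi_N\eta_N$. Therefore
$$
e_N\prec\tilde e_N\prec e_N. \tag{3.7}
$$

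**Lemma 8.** For $N\ge K^\theta$ we have $\partial_t\tilde e_N+\partial_x\tilde j_N=\tilde S_N$, where
$$
|\tilde j_N|\prec N^\sigma\tilde e_N,\qquad\sup_{|J|=N^\sigma}\|\tilde S_N\|_{L^1(I\times J)}\lesssim N^\sigma\zeta_N.
$$
The measure in the first bound depends only on $N$ and $a,G,s$.

*Proof.* Let $w=u_{\le N}$, $W=b(D)w$ and $\mathcal R=P_{\le N}f(u)-f(w)$. Abbreviate $a(D),b(D)$ to $a,b$. Since $iw_t=bW+f(w)+\mathcal R$,
$$
\partial_t|W|^2=2\operatorname{Im}\big[\overline W\,(aW+bf(w)+b\mathcal R)\big],\qquad
\partial_tG(w)=2\operatorname{Im}\big[\overline{f(w)}\,(bW+\mathcal R)\big].
$$
By (2.6), $\partial_te_N+\partial_xj=S$ with
$$
j=\operatorname{Im}\Phi_a(W,W)+2\operatorname{Im}\Phi_b(W,f(w)),\qquad
S=2\operatorname{Im}\big[(b\mathcal R)\overline W+\mathcal R\,\overline{f(w)}\big].
$$
Set $\tilde j_N=\Pi_Nj$ and $\tilde S_N=\Pi_NS$.

*The flux.* We have $|W|\le e_N^{1/2}$ and $|f(w)|\lesssim e_N^{p/(p+1)}$. Since $\frac12+\frac p{p+1}=1+\frac\kappa2$, Jensen's inequality gives
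$$
(\eta_Q*|W|)(\eta_Q*|f(w)|)\lesssim(\eta_Q*e_N)^{1+\kappa/2}.
$$
By (2.2) and Lemma 7,
$$
\|\eta_Q*e_N\|_\infty^{\kappa/2}\lesssim(QN^\sigma\Lambda_N)^{\kappa/2}\le Q^{1/2}N^{\sigma/2}.
$$
Hence (2.7) yields
$$
|j|\lesssim\sum_{Q\lesssim N}(QN)^{\sigma/2}\,\eta_Q*e_N.
$$
Applying the positive operator $\Pi_N$ proves the first bound.

*The source.* We have $w=\ell+P_{\le N}h$ and $P_{\le N}f(\ell)=f(\ell)$. Thus
$$
\mathcal R=P_{\le N}\big[f(\ell+h)-f(\ell)\big]-\big[f(\ell+P_{\le N}h)-f(\ell)\big].
$$
Its part linear in $h$ is
$$
\mathcal R_1=f'(\ell)P_{>N}h-P_{>N}\big(f'(\ell)h\big),
$$
which has spectrum in $7N/8\le|\xi|\lesssim N$. Taylor's formula gives
$$
|\mathcal R_1|\prec U^{p-1}|h|,\qquad|\mathcal R-\mathcal R_1|\prec U^{p-2}|h|^2.
$$
The function $S_1=2\operatorname{Im}[(b\mathcal R_1)\overline{b\ell}+\mathcal R_1\overline{f(\ell)}]$ has spectrum in $|\xi|\ge3N/4$, so $\Pi_NS_1=0$. The difference $S-S_1$ is twice the imaginary part of
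$$
b(\mathcal R-\mathcal R_1)\,\overline W+(b\mathcal R_1)\,\overline{bP_{\le N}h}
+(\mathcal R-\mathcal R_1)\,\overline{f(w)}+\mathcal R_1\,\overline{(f(w)-f(\ell))}.
$$
On functions with spectrum in $|\xi|\lesssim N$, the operator $b$ is convolution with a kernel of $L^1$ norm $O(N^{m/2})$. So the first two terms are $\prec N^mU^{p-1}|h|^2$. The last two are $\prec U^{2p-2}|h|^2$, and $\|U\|_\infty^{p-1}\lesssim N^m$ by (3.3). Therefore $|\tilde S_N|\prec N^mU^{p-1}|h|^2$, and (2.5) finishes the proof. ∎

Now let $T\ge1$. Suppose $[0,t]\subset[0,T]$ is divided into intervals $I_i$ of length at most $1$, and that $u$ is controlled on each $I_i$ with a base $K_i\le N$. Lemmas 6 and 8 and (3.7) give a constant $C_2\ge1$ such that
$$
\mathcal E_N(t)\le C_2T\Big(\mathcal E_N(0)+\sum_i\zeta_N(I_i)\Big). \tag{3.8}
$$

## 4. The main estimate

**Proposition 9.** There is a negative power of two $\epsilon=\epsilon(a,G,s)$ such that, for $N\ge K^\theta/\epsilon$,
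$$
Y_N\lesssim\Lambda_N^{(p+1)/2}\,\bar\mu_N+\Lambda_N\big(\zeta_N+\zeta_{\epsilon N}\big).
$$

*Proof.* Let $\epsilon\le1/16$ and $M=\epsilon N$. Until $\epsilon$ is fixed, implicit constants are independent of it.

Choose $\vartheta\in C_c^\infty(-1,1)$ with $\sum_{n\in\mathbb Z}\vartheta(\xi-n)=1$. Then $u_N$ is a sum of $O(1/\epsilon)$ pieces $v=\vartheta(D/M-n)u_N$. Fix one piece, and put $\xi_0=nM$ and $V=a'(\xi_0)$. By (A), $|V|\sim N^\sigma$. The symbol
$$
r(\xi)=\big(a(\xi)-a(\xi_0)-V(\xi-\xi_0)\big)\,\varphi\big((\xi-\xi_0)/M\big)
$$
satisfies $|r^{(j)}|\lesssim_jN^{m-2}M^{2-j}$. Lemma 5 therefore applies to $r$ with $Q=M$ and $\lambda\sim\epsilon N^\sigma$.

For $y\in\mathbb R$, consider the two densities
$$
\rho_1(t,x)=\tilde e_M(t,x+y),\qquad\rho_2(t,x)=|v(t,x)|^2.
$$
They satisfy $\partial_t\rho_i+\partial_xj_i=S_i$. Here $j_1,S_1$ are the translates of $\tilde j_M,\tilde S_M$, and
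$$
j_2=V|v|^2+\operatorname{Im}\Phi_r(v,v),\qquad S_2=2\operatorname{Im}\big(\bar v\,\vartheta(D/M-n)P_Nf(u)\big).
$$
By Lemmas 8 and 5,
$$
|j_1|\prec\epsilon^\sigma N^\sigma\rho_1,\qquad|j_2-V\rho_2|\prec\epsilon N^\sigma\rho_2. \tag{4.1}
$$

Let $\chi$ range over the translates of $\chi_0(x/N^\sigma)$, and set
$$
\mathcal Y=\sup_{\chi,y}\int_I\int\chi^2\rho_1\rho_2\,dx\,dt.
$$
This is finite because both densities are bounded. Differentiate the interaction functional
$$
\iint_{x_1<x_2}(\chi\rho_1)(t,x_1)\,(\chi\rho_2)(t,x_2)\,dx_1\,dx_2,
$$
using $\partial_t(\chi\rho_i)+\partial_x(\chi j_i)=\chi S_i+\chi'j_i$. Integrating over $I$ gives
$$
\Big|\int_I\int\chi^2(\rho_1j_2-j_1\rho_2)\Big|\le A_1A_2+A_1B_2+A_2B_1, \tag{4.2}
$$
where
$$
A_i=\sup_{\chi,y,t}\int\chi\rho_i,\qquad B_i=\sup_{\chi,y}\|\chi S_i+\chi'j_i\|_{L^1(I\times\mathbb R)}.
$$
The supremum defining $\mathcal Y$ allows $\rho_1$ and $\rho_2$ to be translated independently. Hence (4.1) and (4.2) imply
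$$
|V|\,\mathcal Y\le C(\epsilon^\sigma+\epsilon)N^\sigma\mathcal Y+A_1A_2+A_1B_2+A_2B_1.
$$
Fix $\epsilon$ so small that the first term on the right is at most $\frac12|V|\mathcal Y$.

Now $\Lambda_M\sim\Lambda_N$. By (3.2), Lemma 8, (3.4), (2.5) and $|I|\le1$,
$$
A_1\lesssim N^\sigma\Lambda_N,\quad B_1\lesssim N^\sigma(\Lambda_N+\zeta_M),\quad
A_2\lesssim\frac{\bar\mu_N}N,\quad B_2\lesssim\frac{\bar\mu_N+\zeta_N}N.
$$
Since $\bar\mu_N\lesssim\Lambda_N$, it follows that
$$
N\mathcal Y\lesssim\Lambda_N(\bar\mu_N+\zeta_N+\zeta_M).
$$
Finally, $U^{p+1}\lesssim e_M+\|u_{>M}\|_\infty^{p+1}$. By (3.7) and (3.2),
$$
N[v]_{p+1,N}^2\lesssim N\mathcal Y+\Lambda_N^{(p+1)/2}\bar\mu_N.
$$
Summing over the pieces $v$ proves the proposition. ∎

**Proposition 10.** There is a constant $C_3\ge1$ such that
$$
\zeta_N\le C_3\,|I|^{2/(p+1)}E^{(p+1)/2}\,\omega_N\qquad(cN\ge1). \tag{4.3}
$$
Moreover,
$$
Y_N\lesssim E^{(p+3)/2}\,\omega_N\qquad(N\ge cK). \tag{4.4}
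$$

*Proof.* Put $H=E^{(p+1)/2}$ and $Z_*=\sup_{N\ge2}Z_N/\omega_N$. By (3.3),
$$
Z_N\lesssim|I|K^m\bar\mu_N. \tag{4.5}
$$
Together with (3.2), this shows that $Z_*<\infty$. By (3.1), $\zeta_N\lesssim Z_*\omega_N$ whenever $cN\ge1$.

Suppose first that $2\le N<K^\theta/\epsilon$. Then $K\lesssim(K/N)^{p+1}$, so (4.5) and (3.2) give
$$
Z_N\lesssim|I|E(K/N)^{m(p+1)+\sigma}\le|I|E\omega_N.
$$

Now suppose $N\ge K^\theta/\epsilon$. We have
$$
\Lambda_N^{(p-1)/2}\bar\mu_N\lesssim H\omega_N.
$$
For $N\ge K$ this follows from $\bar\mu_N\le\omega_N$. For $N<K$ it follows from $\bar\mu_N\lesssim\Lambda_N$ and $B\ge\sigma(p+1)/2$. Combine Proposition 9 with the first inequality in (3.1). Since $\kappa/(1-\kappa)=(p-1)/2$,
$$
\begin{aligned}
Z_N&\lesssim|I|^{1-\kappa}\Big(\Lambda_N^{(p-1)/2}\bar\mu_N+\big(\Lambda_N^{(p-1)/2}\bar\mu_N\big)^{1-\kappa}(Z_*\omega_N)^\kappa\Big)\\
&\lesssim|I|^{1-\kappa}\big(H+H^{1-\kappa}Z_*^\kappa\big)\,\omega_N.
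\end{aligned}
$$

The two cases give
$$
Z_*\lesssim|I|^{1-\kappa}\big(H+H^{1-\kappa}Z_*^\kappa\big).
$$
As $\kappa<1$ and $Z_*<\infty$, we first obtain $Z_*\lesssim H$, and then $Z_*\lesssim|I|^{1-\kappa}H$. This proves (4.3). Substituting (4.3) in Proposition 9 gives (4.4), because $cK\ge K^\theta/\epsilon$ for large $K_*$. ∎

## 5. Proof of Theorem 1 and Corollary 3

The function $\overline{u(-t,-x)}$ solves (1.1) with $G(\bar z)$ in place of $G(z)$. It therefore suffices to consider $t\ge0$.

Let $\|u_0\|_{X^s}\le R$. By (2.1) and $s>1/2$,
$$
N^{-\sigma/2}\|b(D)g_{\le N}\|_{(N)}\lesssim\sum_{M\le N}M^{1/2}\|g_M\|_{(M)}\lesssim\|g\|_{X^s}.
$$
Thus the functionals $\mathcal E_N$ are bounded and Lipschitz on bounded subsets of $X^s$, uniformly in $N$. The same holds for $N^\alpha\mu_N$. Consequently
$$
\mathcal E_N(0)\le E_0=E_0(R),\qquad\mu_N(0)\le R^2N^{-\alpha},
$$
and the functions $\sup_{N\ge K}\mathcal E_N(t)$ and $\sup_{N\ge K}N^\alpha\mu_N(t)$ are continuous in $t$.

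Fix $T\ge1$, and let $T'\le T$ lie within the lifespan of $u$. Choose parameters in the following order:

- $E=4C_2T(E_0+1)$;
- a dyadic $\Gamma$ with $\Gamma^\alpha\ge4C_1$;
- $\delta\in(0,1)$ with $C_3\,\delta^{2/(p+1)}E^{(p+1)/2}=1/(4C_1)$;
- a dyadic $K_0\ge K_*$ with $E\le K_0^{\sigma/p}$ and $R^2\le(K_0/\Gamma)^\alpha$.

Put $K_j=\Gamma^jK_0$ and $I_j=[j\delta,(j+1)\delta]\cap[0,T']$. Let $\omega^j$ be the weight with base $K_j$ given by $\omega_N^j=(K_j/N)^\alpha$ for $N\ge K_j$. We claim that
$$
\mathcal E_N(t)\le\tfrac12E,\qquad\mu_N(t)\le\tfrac12\omega_N^j\qquad(t\in I_j,\ N\ge K_j). \tag{5.1}
$$

We argue by induction on $j$. At $t=j\delta$ we have $\mathcal E_N\le E/2$ and $\mu_N\le\Gamma^{-\alpha}\omega_N^j$ for all $N\ge K_j$. This follows from the choice of parameters if $j=0$, and from the previous step otherwise.

Suppose $u$ is $(K_j,E,\omega^j)$-controlled on $[j\delta,t]\subset I_j$. For $N\ge K_j$, (3.6) and (4.3) give
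$$
\mu_N(t)\le C_1\Big(\Gamma^{-\alpha}+\frac1{4C_1}\Big)\omega_N^j\le\tfrac12\omega_N^j.
$$
Similarly, (3.8) and (4.3) give
$$
\mathcal E_N(t)\le C_2T\Big(E_0+\frac14\sum_{i\le j}(K_i/N)^\alpha\Big)\le C_2T(E_0+1)=\tfrac14E.
$$
These bounds strictly improve the control hypothesis, so (5.1) follows by continuity.

By (3.3), $\|u(t)\|_\infty\lesssim(K_0\Gamma^{T/\delta})^m$ on $[0,T']$. This bound depends on $R$ and $T$ but not on $T'$. Lemma 4 now proves Theorem 1. ∎

*Proof of Corollary 3.* If $g\in C_b^r$ or $g\in H^r_{\rm uloc}$, then $\|g_N\|_{(1)}\lesssim_gN^{-r}$. By (2.1), $g\in X^s$ for $s<r-\sigma/2$. This allows $s>1/2$ when $r>m/2$.

The almost periodic elements of $X^s$ with frequencies in a given subgroup form a closed subalgebra, which contains the constants and is stable under conjugation. It is also invariant under $e^{-ita(D)}$, because $e^{-ita(D)}P_{\le N}$ has an integrable kernel and $P_{\le N}g\to g$ in $X^s$. As in [17], the Picard iterates stay in this subalgebra. By Theorem 1, finitely many local steps reach any given time. ∎

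## 6. Proof of Theorem 2

Assume (C). In this section $C$ in an exponent, and $\gamma>0$, depend only on $m,p,s$ and may change from line to line. We first show that the source in the mass law gains a power of $K$.

**Lemma 11.** Let $u$ be $(K,E,\omega)$-controlled on $I$, with $|I|\le1$, and let $N\ge cK$. Let $\chi$ be real, smooth and supported in an interval of length $2N^\sigma$, with $|\chi|+|\chi'|\lesssim1$. Then
$$
N\Big|\int_I\int\chi\,\Sigma_N\Big|\lesssim E^CK^{-\gamma}\omega_N. \tag{6.1}
$$

*Proof.* Put $\beta=1/(2(p+1)^2)$ and choose a dyadic $Q\sim NK^{-\beta}$. For large $K_*$ we have $K^\theta\le Q\le cN/2$. Write
$$
w=u_{\le Q},\quad g=u_{>Q},\quad\ell=u_{\le cN},\quad h=u_{>cN},\quad v=u_N.
$$
By (3.1), (3.2) and (4.3),
$$
N[h]_{p-1,N}^2+N\sup_I\|h\|_{(N)}^2\lesssim E^C\omega_N. \tag{6.2}
$$

*Step 1: dispersion.* Let $M>Q$. By (C) and van der Corput's lemma, $\|k_{t,M}\|_\infty\lesssim(|t|M^{m-2})^{-1/2}$. The $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality give
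$$
\|e^{-ita(D)}\widetilde P_M\phi\|_{L_t^4L_x^\infty}\lesssim M^{(2-m)/4}\|\phi\|_{L^2}.
$$
For $|J'|=M^\sigma$ it follows that
$$
\|e^{-ita(D)}\widetilde P_M\phi\|_{L^4([0,1];L^\infty(J'))}\lesssim M^{(2-m)/4}\|\phi\|_{(M)}.
$$
Indeed, by (2.4), the part of $\phi$ at distance at least $CM^\sigma$ from $J'$ contributes only $O(M^{(1-3m)/2}\|\phi\|_{(M)})$.

By (3.1)–(3.4),
$$
\|u_M\|_{(M)}+K^{-m\theta}\|P_Mf(u)\|_{(M)}\lesssim(\Lambda_M/M)^{1/2}.
$$
Divide $I$ into $O(K^{m\theta})$ intervals of length at most $K^{-m\theta}$, and use Duhamel's formula on each. This gives
$$
\int_I\|u_M\|_{L^\infty(J')}^4\,dt\lesssim K^{m\theta}M^{-m}\Lambda_M^2.
$$

Any interval $J$ of length $2N^\sigma$ is covered by $O(K^{\sigma\beta})$ such intervals $J'$. Also $\Lambda_M\lesssim EK^{\sigma\beta}$. Summing over $M>Q$, we get
$$
\|g\|_{L^4(I;L^\infty(J))}^4\lesssim E^2K^{3\sigma\beta+m\theta}Q^{-m}\lesssim E^2K^{4m\beta-m/(p+1)}.
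$$
Since $p\ge3$ and $\|g\|_\infty^2\lesssim EK^{\sigma\beta}$, our choice of $\beta$ yields
$$
\int_I\|g\|_{L^\infty(J)}^{p-1}\,dt\le\|g\|_{L^\infty_{t,x}}^{p-3}\,\|g\|_{L^4(I;L^\infty(J))}^2\lesssim E^CK^{-m/(4(p+1))}. \tag{6.3}
$$

*Step 2: linearisation around $w$.* We have $\ell+\tau h-w=g-(1-\tau)h$ and $h=P_{>cN}g$. Taylor's formula therefore gives
$$
|f(u)-f(\ell)-f'(w)h|\prec U^{p-2}|g||h|.
$$
The kernel of $P_N$ is real and has first absolute moment $O(1/N)$. Since $|\partial_xf'(w)|\prec QU^{p-1}$,
$$
|P_N(f'(w)h)-f'(w)v|\prec(Q/N)\,U^{p-1}|h|.
$$
Hence $\Sigma_N$ equals $2\operatorname{Im}(\bar vf'(w)v)$ up to two errors, which are
$$
\prec U^{p-2}|g||h|^2\qquad\text{and}\qquad\prec K^{-\beta}U^{p-1}|h|^2.
$$
The second satisfies (6.1) by (2.5) and (6.2). For the first, apply Hölder's inequality with respect to translates of the measure $|h|^2\,dx\,dt$. Its integral over $I\times\operatorname{supp}\chi$ is at most a constant times
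$$
\big([h]_{p-1,N}^2\big)^{\frac{p-2}{p-1}}
\Big(\sup_I\|h\|_{(N)}^2\ \sup_{|J|=2N^\sigma}\int_I\|g\|_{L^\infty(J)}^{p-1}\,dt\Big)^{\frac1{p-1}}.
$$
This satisfies (6.1) by (6.2) and (6.3).

Since $f_z=G_{z\bar z}$ is real,
$$
\operatorname{Im}(\bar vf'(w)v)=-\operatorname{Im}\big(\overline{f_{\bar z}(w)}\,v^2\big).
$$
It remains to estimate $\int_I\int Fv^2$, where $F=\chi\,\overline{f_{\bar z}(w)}$.

*Step 3: normal form.* Write $\phi^\flat=(a(D)+a(-D))^{-1}\phi$ and $f_N=P_Nf(u)$. By (3.4),
$$
|v^\flat|\prec N^{-m}|h|,\qquad|f_N^\flat|\prec N^{-m}U^{p-1}|h|.
$$
The equation and (2.6) give
$$
v^2=i\partial_t(vv^\flat)+\partial_x\Phi_a\big(v,\overline{v^\flat}\big)-f_Nv^\flat-vf_N^\flat. \tag{6.4}
$$
By (3.3), $\|U\|_\infty^{p-1}\lesssim Q^m$. The equation for $w$ then gives $|w_t|\prec Q^mU$. Consequently
$$
\|F\|_\infty\lesssim Q^m,\qquad|F_t|\prec Q^mU^{p-1},\qquad|F_x|\prec QU^{p-1}.
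$$
Multiply (6.4) by $F$ and integrate by parts in $t$ and $x$. The boundary terms in time are $O((Q/N)^m\sup_I\|h\|_{(N)}^2)$. By (2.7) and (3.4), each remaining integrand is
$$
\prec\big((Q/N)^m+Q/N\big)U^{p-1}|h|^2.
$$
Since $Q/N\sim K^{-\beta}$, the bounds (2.5) and (6.2) complete the proof. ∎

*Proof of Theorem 2.* Fix $T\ge1$ and put $E=4C_2T(E_0+1)$. Let $K\ge\max(K_*,E^{p/\sigma})$ be a dyadic number to be chosen. For $N\ge K$ define the frequency envelope
$$
d_N=\sum_{M\ge K}\min(M/N,N/M)^{\alpha/2}\big(\mathbf 1_{M=K}+M^\alpha\mu_M(0)\big).
$$
Then
$$
d_K\ge1,\qquad\sum_{N\ge K}d_N\lesssim1+R^2,\qquad2^{-\alpha/2}\le d_{2N}/d_N\le2^{\alpha/2}.
$$
For $\iota\in(0,1]$, let $\omega$ be the weight with base $K$ given by
$$
\omega_N=\Big(\frac KN\Big)^\alpha\frac{d_N+\iota}{d_K+\iota}\qquad(N\ge K).
$$
The parameter $\iota$ ensures that $\sup_{N\ge K}\mu_N(t)/\omega_N$ is continuous in $t$. No estimate below depends on it. We have
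$$
\mu_N(0)\lesssim_RK^{-\alpha}\omega_N\qquad(N\ge cK).
$$

Suppose $u$ is $(K,E,\omega)$-controlled on $[0,t]$, where $t\le T$. Apply Lemma 6 to (3.5). To bound the source, split time into $O(T)$ intervals of length at most $1$. Split the spatial cutoff, by a smooth partition of unity, into $O(T)$ cutoffs as in Lemma 11. For $N\ge cK$ we obtain
$$
\sup_{[0,t]}\mu_N\lesssim T\mu_N(0)+T^2E^CK^{-\gamma}\omega_N\lesssim_RT^CK^{-\gamma}\omega_N. \tag{6.5}
$$
On each of these time intervals, (3.1), (4.4) and (6.5) give
$$
Z_N\lesssim_RT^CK^{-\gamma}\omega_N\quad(N\ge cK),\qquad\text{hence}\qquad\zeta_N\lesssim_RT^CK^{-\gamma}\quad(N\ge K).
$$
By (3.8),
$$
\sup_{[0,t]}\mathcal E_N\le C_2T\big(E_0+C_RT^CK^{-\gamma}\big)\qquad(N\ge K). \tag{6.6}
$$

Choose $K\sim C_R'T^{A'}$, with $A'=A'(m,p,s)$ and $C_R'$ sufficiently large. Then the control hypothesis holds at $t=0$. Moreover, (6.5) and (6.6) improve it to $\mu_N\le\omega_N/2$ and $\mathcal E_N\le E/2$ for $N\ge K$. By continuity, $u$ is controlled on all of $[0,T]$.

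By (3.3), $\|u(t)\|_\infty\lesssim K^m$ on $[0,T]$. Letting $\iota\to0$ gives
$$
\sum_{N\ge K}N^{2s}\|u_N(t)\|_{(N)}^2=\sum_{N\ge K}N^\alpha\mu_N(t)\le K^\alpha\sum_{N\ge K}d_N\lesssim_RK^\alpha.
$$
For $N<K$ we use $\|u_N\|_{(N)}\lesssim K^{\sigma/2}\|u\|_\infty$. Thus $\|u(t)\|_{X^s}\lesssim_RK^C\lesssim_RT^A$ on $[0,T]$. Negative times follow by the symmetry used in Section 5. ∎
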